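\documentclass[12pt,reqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newcommand{\mk}[1]{\mathfrak{#1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\bg}{\bar{\mathfrak g}}
\newcommand{\F}{\mathcal{F}}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\Inn}{Inn}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Cl}{Cl}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{mainthm}{Main theorem}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title[Cohomogeneity-one actions on homogeneous spaces]{Classification of cohomogeneity-one actions on noncompact homogeneous spaces}
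\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify isometric cohomogeneity-one actions on all Riemannian homogeneous spaces in terms of compact groups and linear algebra. On homogeneous Hadamard manifolds and on simply connected noncompact homogeneous Einstein manifolds, the actions form three families, and we give a criterion for two of them to be orbit-equivalent.
\end{abstract}

\maketitle

\section{Introduction}

A closed connected group of isometries of a complete Riemannian manifold $M$ acts with \emph{cohomogeneity one} if its generic orbits are hypersurfaces. Such an action (a \emph{C1-action}, for short) turns invariant partial differential equations into ordinary ones, and many Einstein metrics and metrics of special holonomy were found this way. Its regular orbits are the homogeneous hypersurfaces of $M$. Two actions are \emph{orbit-equivalent} if an isometry carries the orbits of one onto those of the other. The basic problem is to find all C1-actions on a given $M$ up to orbit equivalence. If $M$ is not homogeneous, there is at most one, namely that of the identity component $I^0(M)$ of the isometry group. So this is a problem about homogeneous spaces.

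Most of what is known concerns symmetric spaces. Hsiang and Lawson solved the problem for spheres \cite{HL}, and Kollross for irreducible spaces of compact type \cite{Ko}. For the noncompact type, Berndt and Br\"uck found the first continuous families with a singular orbit \cite{BB}. Berndt and Tamaru treated actions without singular orbits \cite{BT03}, actions with a totally geodesic singular orbit \cite{BT04}, and spaces of rank one \cite{BT07}; the last case was finished in \cite{DDR}. In \cite{BT13} they introduced two methods, the canonical extension and the nilpotent construction, and their structure theory was extended to reducible spaces in \cite{DDO}. Sanmart\'in-L\'opez and Solonenko \cite{SS} then determined the outcome of the nilpotent construction and so completed the list. They left open the \emph{problem of congruence}, that is, which entries of the list are orbit-equivalent. Symmetric spaces of mixed type were studied by Otero, Solonenko, and Tamaru \cite{OST}.

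For noncompact homogeneous spaces that are not symmetric, we know of classifications only in low dimensions (see \cite{DM,DFO}), and of examples in Damek--Ricci spaces \cite{DD}. The isometry group now has a radical, whose subalgebras cannot be listed, and the root space computations of \cite{SS} are not available. In this article we solve the problem for every homogeneous space, up to questions about compact groups.

Let $M$ be a simply connected Riemannian homogeneous space and $G$ a closed connected transitive group of isometries, for instance $I^0(M)$. Write $\mk r$ for the radical of $\mk g$, and $\bg$ for the sum of the noncompact simple ideals of a fixed Levi complement. We regard $\bg$ both as a subalgebra and as a quotient of $\mk g$. The group $G$ acts on the symmetric space $Y$ of $\bg$, which is a point if $\bg=0$. The stabilizer $G_o$ of a base point $o\in M$ fixes some $y\in Y$, and this gives an equivariant fibration $\pi\colon M\to Y$. The Lie algebra $\mk k=\mk g_y/\mk r$ is compact. We denote the image of $\mk g_o$ in it by $\mk l$.

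Fix an Iwasawa decomposition $\bg=\bg_y\oplus\mk a\oplus\mk n$ with simple roots $\Lambda$. A subset $\Phi\subseteq\Lambda$ determines a parabolic subalgebra of $\bg$ and a boundary component $B_\Phi$ of $Y$, whose isometry Lie algebra is $\mk g'_\Phi\subseteq\bg$. Let $\mk q_\Phi\subseteq\mk g$ be the preimage of that parabolic subalgebra, $Q_\Phi$ its connected subgroup, and $\mk u_\Phi=[\mk q_\Phi,\rad\mk q_\Phi]$. Then
\begin{equation}\label{eq:levi}
\mk q_\Phi/\mk u_\Phi=\mk g'_\Phi\oplus\mk c_\Phi\oplus\mk z_\Phi,
\end{equation}
where $\mk c_\Phi$ is compact semisimple and $\mk z_\Phi$ is abelian.

Take a $\mk g'_\Phi$-invariant subspace $\mk w\subset\mk u_\Phi$ containing $[\mk u_\Phi,\mk u_\Phi]$. Put $V=\mk u_\Phi/\mk w$, and let $G'$ be the identity component of the normalizer of $\mk w$ in $Q_\Phi$. Extending the terminology of \cite{SS}, we call $\mk w$ \emph{admissible} if $G'$ acts transitively on $M$ and nontrivially on $V$. We call it \emph{protohomogeneous} if $\dim V=1$ or $G'_o$ is transitive on the rays of $V$. If both conditions hold, then $V$ has a complementary subalgebra in $\mk g'/\mk w$, unique up to conjugation (Proposition \ref{prop:affine}). Its preimage generates a group $H_{\Phi,\mk w}$.

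\begin{mainthm}
Let $M=G/G_o$ be a simply connected Riemannian homogeneous space. A closed connected subgroup of $G$ acts on $M$ with cohomogeneity one if and only if it has the same orbits as a $G$-conjugate of one of the following connected groups $H\subseteq Q_\Phi$.
\begin{enumerate}[\normalfont(a)]
\item \emph{Reductive type.} The algebra $\mk h$ is the preimage of $\mk h_\Phi\oplus\mk c_\Phi\oplus\mk z_\Phi$, where $\mk h_\Phi\subset\mk g'_\Phi$ generates a C1-action on $B_\Phi$ with a totally geodesic orbit. Moreover, $(\mk h\cap\mk g_{\pi(x)})+\mk g_x=\mk g_{\pi(x)}$ for some $x$ such that $H\cdot\pi(x)$ is a hypersurface of $Y$.
\item \emph{Compact type.} The algebra $\mk h$ is the preimage of $\mk g'_\Phi\oplus\mk c\oplus\mk z_\Phi$, where $\mk c$ is the Lie algebra of a closed subgroup of $\Inn(\mk c_\Phi)$. Moreover, $\min_{k\in\Inn(\mk k)}\codim_{\mk k}\bigl((\mk h\cap\mk g_y)/\mk r+k\mk l\bigr)=1$.
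\item \emph{Character type.} The group $H$ is the kernel of a nontrivial homomorphism $G'\to\R$, where $G'\subseteq Q_\Phi$ is closed, connected, and transitive, and $\mk g'\supseteq\mk g'_\Phi+\mk u_\Phi$.
\item \emph{Affine type.} $H=H_{\Phi,\mk w}$, where $\mk w$ is admissible and protohomogeneous.
\end{enumerate}
In case {\normalfont(d)}, either $\mk g'_\Phi$ acts trivially on $V$, or its image and $V$ form one of the pairs
\begin{equation}\label{eq:list}
\begin{gathered}
(\mk{sl}(k,\R),\R^k),\quad(\mk{sl}(k,\C),\C^k),\quad(\mk{sl}(k,\HH),\HH^k),\\
(\mk{sp}(2k,\R),\R^{2k}),\quad(\mk{sp}(2k,\C),\C^{2k})\quad(k\ge2),\qquad(\mk{so}(9,1),\R^{16}).
\end{gathered}
\end{equation}
\end{mainthm}

The algebras $\mk h_\Phi$ in (a) are known from \cite{BT04,DDO}. Thus the theorem determines both the noncompact semisimple part and the nilpotent part of an action. The conditions that remain concern subalgebras of compact Lie algebras and their invariant subspaces. We do not solve these. In particular, type (b) contains all C1-actions on compact simply connected homogeneous spaces, about which the theorem says nothing new. Spaces that are not simply connected are covered by Remark \ref{rem:cover}.

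Type (b) and the transitivity conditions disappear for the most studied noncompact spaces. We call $M$ a \emph{triangular solvmanifold} if it is a simply connected solvable Lie group $S$ with a left-invariant metric, and all eigenvalues of the adjoint representation of $\mk s$ are real. Examples are:
\begin{itemize}
\item all homogeneous Hadamard manifolds \cite{Al75,AW};
\item all simply connected noncompact homogeneous Einstein manifolds \cite{BL,He,La}, hence all homogeneous bounded domains and Damek--Ricci spaces;
\item all simply connected nilpotent groups with a left-invariant metric.
\end{itemize}
For such $M$ we take $G=I^0(M)$ and write $\Gamma$ for the compact group of orthogonal automorphisms of $\mk s$. Given a character $\chi\colon\mk s\to\R$ with dual vector $H_\chi\in\mk s$, put
\[
\mk s^\chi=\bigl\{\xi\in\mk s\ominus\R H_\chi \bigm| \langle\xi,[X,Z]\rangle=\chi(X)\langle\xi,Z\rangle-\chi(Z)\langle\xi,X\rangle\ \text{ for all } X,Z\in\mk s\bigr\}.
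\]
This space vanishes unless $\chi$ is zero or a weight of the adjoint representation. For any subspace $\mk v\subseteq\mk s^\chi$, the complement $\mk s\ominus\mk v$ is a subalgebra. Let $S_{\mk v}$ be its group and $\Gamma_{\mk v}$ the stabilizer of $\mk v$. We will see that $\mk s\subseteq\mk q_\varnothing$ for a suitable Iwasawa decomposition, and that $\mk p_\Phi=\mk g'_\Phi+\mk s$ is then a subalgebra.

\begin{thmA}\label{thm:A}
Up to orbit equivalence, the C1-actions on a triangular solvmanifold are exactly the following.
\begin{enumerate}[\normalfont(a)]
\item The action of $\Gamma^0_{\mk v}\ltimes S_{\mk v}$, where $\mk v\ne0$ is a subspace of some $\mk s^\chi$, and either $\dim\mk v=1$ or $\Gamma_{\mk v}$ is transitive on the unit sphere of $\mk v$.
\item The action generated by $\mk h\subset\mk p_\Phi$, obtained as follows. Take an ideal $\mk w$ of $\mk p_\Phi$ inside $[\mk p_\Phi,\rad\mk p_\Phi]$, with quotient $V$, such that $(\mk g'_\Phi,V)$ appears in \eqref{eq:list}. Then $\mk h/\mk w$ is the complement of $V$ in $\mk p_\Phi/\mk w$ for which $\mk h\supseteq\mk p_\Phi\cap\mk g_o$.
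\item The pull-back under $\pi$ of the canonical extension of a C1-action on some $B_\Phi$ with a totally geodesic orbit.
\end{enumerate}
\end{thmA}

If $M=Y$ is symmetric, the spaces $\mk s^\chi$ are $\mk a$ and the simple root spaces. In that case \cite{SS} shows further that family (b) contributes only two new actions, both related to $\mathrm G_2$. The list in \cite{SS} presents each C1-action on $Y$ as the pull-back of a foliation $\F$ of $Y/N_\Phi\cong B_\Phi\times A_\Phi$. We call the pairs $(\Phi,\F)$ in that list \emph{basic} and recall them in Section \ref{sec:congruence}. Our last result deals with the problem of congruence. Part (b) applies in particular to symmetric spaces, where the case without singular orbits was settled in \cite{BT03,So}.

\begin{thmA}\label{thm:B}
Let $M$ be a triangular solvmanifold. Every C1-action on $M$ is either transitive on $Y$ or pulled back from $Y$.
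\begin{enumerate}[\normalfont(a)]
\item Two actions from Theorem {\normalfont\ref{thm:A}} that are transitive on $Y$ are orbit-equivalent if and only if the normal spaces at $o$ of their orbits differ by an element of $\Gamma$.
\item Two basic pairs $(\Phi_1,\F_1)$ and $(\Phi_2,\F_2)$ give orbit-equivalent actions on $M$ if and only if some $\gamma\in\Gamma$ satisfies $\gamma\Phi_1=\Phi_2$ and carries $\F_1$ to a $G'_{\Phi_2}A_{\Phi_2}$-translate of $\F_2$.
\end{enumerate}
\end{thmA}

Our strategy is as follows. As in \cite{BT13}, we place the acting group in a parabolic subgroup. We first enlarge it as far as possible without changing its orbits, so that every larger connected group is transitive. The key step is to show that a subspace invariant under a transitive subalgebra of $\mk q_\Phi$ is invariant under all of $\mk u_\Phi$. This replaces the analysis of the admissibility condition in \cite{SS} and uses no root spaces. Together with the vanishing of a first cohomology group, it forces $\mk h$ to contain $[\mk u_\Phi,\mk u_\Phi]$. The orbit space then comes from an affine action, and the list \eqref{eq:list} comes from the theory of doubly transitive Lie groups. The theorem of \cite{SS} is used only for Theorem \ref{thm:B}(b).

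Section \ref{sec:prelim} collects preliminaries. Section \ref{sec:types} shows that the four constructions give C1-actions, and Section \ref{sec:adm} shows that there are no others. Theorems \ref{thm:A} and \ref{thm:B} are proved in Sections \ref{sec:solv} and \ref{sec:congruence}.

\section{Preliminaries}\label{sec:prelim}

We keep the notation of the introduction. A subalgebra $\mk f\subseteq\mk g$ is \emph{transitive} if its connected subgroup $F$ is transitive on $M$. Since orbits are complete, this happens as soon as $F$ has an open orbit. In that case $F_o$ is connected, because $M$ is simply connected.

\subsection{Cohomogeneity-one actions}

The orbit space of a C1-action on $M$ is isometric to a line, a half-line, or a compact interval, and its interior points are the principal orbits \cite{Be}. We call the acting group $H$ \emph{saturated} if it is the identity component of the group of all elements of $G$ that preserve every $H$-orbit. Each C1-action has the same orbits as a saturated one.

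\begin{lem}\label{lem:sat}
Let $H\subset G$ act with cohomogeneity one.
\begin{enumerate}[\normalfont(a)]
\item A connected Lie subgroup $H'\supseteq H$ is transitive or has the same orbits as $H$. Hence, if $H$ is saturated, every subalgebra properly containing $\mk h$ is transitive.
\item If $H$ is saturated and $N_{\mk g}(\mk h)\ne\mk h$, then $N_G^0(H)$ is transitive, and $H$ is the kernel of a homomorphism of $N_G^0(H)$ onto $\R$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Suppose that $H'$ is not transitive. A principal $H$-orbit is a complete hypersurface, so it is open and closed in the $H'$-orbit containing it. Thus $H'$ preserves every principal orbit. Being connected, it also preserves each of the at most two remaining orbits.

(b) The group $N_G^0(H)$ is transitive by (a), so it acts transitively and isometrically on $M/H$. Hence $M/H$ is a line and the action on it is by translations. The kernel of this action is connected, as $\R$ is simply connected. It preserves every orbit and therefore equals $H$.
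\end{proof}

\subsection{Parabolic subalgebras}

A subalgebra of $\mk g$ is \emph{parabolic} if it is the preimage of a parabolic subalgebra of $\bg$. We allow $\mk g$ itself. Each parabolic subalgebra is conjugate to some $\mk q_\Phi$, and $Q_\Phi$ is closed. The ideal $\mk u_\Phi$ acts nilpotently in every finite-dimensional representation of $\mk q_\Phi$ \cite[Ch.~I, \S5.3]{Bou}. We write $p\colon\mk q_\Phi\to\mk g'_\Phi$ for the projection given by \eqref{eq:levi}.

The horospherical decomposition $Y\cong B_\Phi\times A_\Phi\times N_\Phi$ gives a $Q_\Phi$-equivariant projection $Y\to B_\Phi$. The \emph{canonical extension} of an action on $B_\Phi$ has as its orbits the preimages of the given ones (see \cite{BT13,SS}).

We use the following facts about real algebraic groups.
\begin{itemize}
\item In a semisimple group, the normalizer of a nontrivial unipotent subgroup lies in a proper parabolic subgroup \cite{BoT71}.
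\item A reductive algebraic subalgebra of a semisimple Lie algebra is stable under a Cartan involution \cite{Mo}.
\item The maximal unipotent subalgebras of an algebraic Lie algebra are conjugate by inner automorphisms \cite[\S8]{BoT65}.
\item A linear Lie algebra and its algebraic hull have the same derived algebra, and a linear Lie algebra generated by nilpotent elements is algebraic \cite[\S7]{Bor}.
\end{itemize}

\begin{lem}\label{lem:minpar}
Suppose that $\mk q_\Phi$ is minimal among the parabolic subalgebras containing a subalgebra $\mk f$. Then either $p(\mk f)$ has a proper totally geodesic orbit in $B_\Phi$, or $\mk f+\mk u_\Phi\supseteq\mk g'_\Phi$. In the second case, the image of $\mk f$ in $\mk q_\Phi/\mk u_\Phi$ is reductive.
\end{lem}

\begin{proof}
By minimality, the algebraic hull $\mk e$ of $p(\mk f)$ lies in no proper parabolic subalgebra of $\mk g'_\Phi$. So it has no unipotent radical and is stable under a Cartan involution $\theta$. The centralizer of a nonzero $X$ with $\theta X=-X$ lies in a proper parabolic subalgebra, so $\theta$ fixes the center of $\mk e$ pointwise. Since $p(\mk f)\supseteq[\mk e,\mk e]$, the algebra $p(\mk f)$ is $\theta$-stable. Its orbit through the fixed point of $\theta$ is therefore totally geodesic.

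Suppose that this orbit is all of $B_\Phi$. Then $p(\mk f)$ contains the $(-1)$-eigenspace of $\theta$, which generates $\mk g'_\Phi$. Let $\mk m$ be the image of $\mk f$ in \eqref{eq:levi}. Then $\mk m\cap\mk g'_\Phi$ is an ideal of $\mk g'_\Phi$, and the quotient by it is a subquotient of the compact Lie algebra $\mk c_\Phi\oplus\mk z_\Phi$. That quotient must vanish. Hence $\mk m$ is the direct sum of $\mk g'_\Phi$ and a compact Lie algebra.
\end{proof}

\begin{lem}\label{lem:unip}
Let $\mk f\subseteq\bg$ be a subalgebra containing the nilradicals $\mk n_1,\mk n_2$ of two parabolic subalgebras $\bar{\mk q}_1,\bar{\mk q}_2$ of $\bg$. After conjugating $\bar{\mk q}_2$ by an element of $F$, the intersection $\bar{\mk q}_1\cap\bar{\mk q}_2$ is parabolic with nilradical $\mk n_1+\mk n_2$.
\end{lem}

\begin{proof}
The subalgebra generated by $\mk n_1$ and $\mk n_2$ is algebraic. After a conjugation inside it, both lie in one unipotent subalgebra, hence in the nilradical of a minimal parabolic subalgebra $\bar{\mk b}$. Taking orthogonal complements for the Killing form gives $\bar{\mk b}\subseteq\bar{\mk q}_1\cap\bar{\mk q}_2$. So both subalgebras are standard with respect to $\bar{\mk b}$, and for those the claim is immediate.
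\end{proof}

\subsection{Representations}

The next theorem is part of the classification of doubly transitive Lie groups, which goes back to Tits. See V\"olklein \cite{Vo} and Kramer \cite[\S6]{Kr}.

\begin{thm}\label{thm:linear}
Let a connected Lie subgroup of $\mathrm{GL}(V)$, $\dim V\ge2$, act transitively on the rays of $V$. Then the noncompact semisimple part of its Lie algebra is zero or forms, together with $V$, one of the pairs in \eqref{eq:list}.
\end{thm}

For the pairs in \eqref{eq:list}, the maximal compact subgroups are $\mathrm{SO}(k)$, $\mathrm{SU}(k)$, $\mathrm{Sp}(k)$, $\mathrm U(k)$, $\mathrm{Sp}(k)$, and $\mathrm{Spin}(9)$. Each of them is transitive on rays.

We also need Whitehead's lemma in the following form. If $\mk m$ is reductive and $V$ is a nontrivial irreducible $\mk m$-module, then
\begin{equation}\label{eq:white}
H^i(\mk m,V)=0\quad\text{for all } i.
\end{equation}
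Indeed, a central element of $\mk m$ or a Casimir element acts invertibly on $V$, and both kinds of elements act as zero on cohomology.

\section{Types of cohomogeneity-one actions}\label{sec:types}

We start with the affine type. It generalizes the nilpotent construction of \cite{BB,BT13}.

\begin{prop}\label{prop:affine}
Let $\mk g'$ be a transitive subalgebra with ideals $\mk w\subset\mk u$. Assume that $\mk g'/\mk u$ is reductive, that $[\mk u,\mk u]\subseteq\mk w$, and that $V=\mk u/\mk w$ is a nontrivial irreducible $\mk g'$-module. Let $\mathbb A$ be the set of subalgebras $\mk h$ with $\mk h+\mk u=\mk g'$ and $\mk h\cap\mk u=\mk w$.
\begin{enumerate}[\normalfont(a)]
\item $\mathbb A$ is an affine space over $V$. The group $G'$ acts on it by affine maps, and $\mk u$ acts by all translations. The stabilizer of $\mk h\in\mathbb A$ is the connected group $H$.
\item $G'_o$ fixes some $\mk h\in\mathbb A$. For this $\mk h$, the $H$-orbits in $M$ correspond to the $G'_o$-orbits in $V$, with equal codimensions.
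\item $H$ is not transitive. It has an orbit of codimension one if and only if $\dim V=1$ or $G'_o$ is transitive on rays. In that case its orbits are closed.
\end{enumerate}
\end{prop}

\begin{proof}
We apply \eqref{eq:white} to $\mk g'/\mk u$. As $H^2=0$, the abelian ideal $V$ has a complement in $\mk g'/\mk w$. The complements form an affine space over the space of $1$-cocycles, which is isomorphic to $V$ because $H^1=H^0=0$. The group $G'$ acts on this affine space through $\Ad$, and $\exp Z$ for $Z\in\mk u$ is the translation by the class of $Z$. The stabilizer of $\mk h$ has Lie algebra $\mk h$, and it is connected because $\mathbb A$ is simply connected. This proves (a).

The group $\Ad(G'_o)$ is relatively compact. So $G'_o$ fixes a point of $\mathbb A$, which we take as the origin, and preserves an inner product on $V$. Both orbit spaces in (b) are then the space of double cosets $H\backslash G'/G'_o$. The $G'_o$-orbits lie in spheres, and the first two claims of (c) follow. If $\dim V=1$, the $H$-orbits are the level sets of $g\cdot o\mapsto g^{-1}\cdot0$. If $G'_o$ is transitive on rays, they are the level sets of $g\cdot o\mapsto|g^{-1}\cdot0|$. In both cases they are closed.
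\end{proof}

\begin{prop}\label{prop:suff}
The groups in the Main theorem are closed and act with cohomogeneity one. In types {\normalfont(a)} and {\normalfont(b)}, the last condition is also necessary for this.
\end{prop}

\begin{proof}
In types (a) and (b), $H$ is the identity component of the preimage of a closed subgroup of $I^0(B_\Phi)$ or of $\Inn(\mk c_\Phi)$. So it is closed.

In type (a), $H$ acts on $Y$ with cohomogeneity one. The orbit $H\cdot x$ is a hypersurface exactly when $H\cdot\pi(x)$ is one and $T_x(H\cdot x)$ contains the tangent space of the fibre of $\pi$. This is the stated condition.

In type (b), $\mk h$ contains $\mk r$ and $\mk a\oplus\mk n$. So $H$ is transitive on $Y$, and every orbit meets the connected fibre $\pi^{-1}(y)$. For $x$ in this fibre, the codimension of $H\cdot x$ is that of $(\mk h\cap\mk g_y)+\mk g_x$ in $\mk g_y$, and it can be computed modulo $\mk r$. As $x$ varies, the image of $\mk g_x$ runs through the $\Inn(\mk k)$-conjugates of $\mk l$. Hence the stated minimum is the cohomogeneity.

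In type (c), the homomorphism vanishes on the compact group $G'_o$. It descends to a submersion $M\to\R$ whose level sets are the $H$-orbits.

In type (d), $G'$ is closed, $V$ is irreducible, and $\mk g'/\mk u_\Phi$ is the sum of $\mk g'_\Phi$ and a compact Lie algebra. So Proposition \ref{prop:affine} applies.
\end{proof}

Every pair in \eqref{eq:list} occurs. If $L\subset\mathrm{GL}(V)$ is the corresponding group and $K$ is its maximal compact subgroup, then $L$ acts on $(L\ltimes V)/K$ with cohomogeneity one.

\section{The admissibility condition}\label{sec:adm}

A transitive subalgebra of $\mk q_\Phi$ need not contain $\mk u_\Phi$, as groups of screw motions of a Euclidean space show. The following weaker statement is all we need. Its proof uses the real form of Borel's fixed point argument (compare \cite{Vi}).

\begin{prop}\label{prop:inv}
Let $\mk f\subseteq\mk q_\Phi$ be a transitive subalgebra. Let $\mk t$ be a solvable ideal of $\mk q_\Phi$ whose elements have only real eigenvalues on $\mk g$, for instance $\mk t=\mk u_\Phi$. Then every $\mk f$-invariant subspace $E\subseteq\mk g$ is $\mk t$-invariant.
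\end{prop}

\begin{proof}
By transitivity, $Q_\Phi=(Q_\Phi)_o\,F$. So the orbit $\mathcal O=Q_\Phi\cdot E=(Q_\Phi)_o\cdot E$ in the Grassmannian of $\mk g$ is compact.

Choose a basis $Z_1,\dots,Z_m$ of $\mk t$ such that each $\mk t_j=\operatorname{span}(Z_1,\dots,Z_j)$ is an ideal in the subalgebra $\mk t_{j+1}$. Suppose that $E_j\in\mathcal O$ is $\mk t_j$-invariant. Then so is $\exp(tZ_{j+1})E_j$ for all $t$. The Pl\"ucker coordinates of this curve are linear combinations of functions $t^ae^{bt}$ with $b$ real, so it converges as $t\to\infty$. The limit lies in $\mathcal O$ and is $\mk t_{j+1}$-invariant. By induction, some point of $\mathcal O$ is $\mk t$-invariant. Since $\mk t$ is an ideal of $\mk q_\Phi$, all points of $\mathcal O$ are.
\end{proof}

\begin{prop}\label{prop:key}
Let $H\subseteq Q_\Phi$ be saturated, with $N_{\mk g}(\mk h)=\mk h$. Put $\mk u=\mk u_\Phi$ and $\mk w=\mk h\cap\mk u$. Assume that $\mk h/\mk w$ is reductive and $\mk w\ne\mk u$. Then $[\mk u,\mk u]\subseteq\mk w$, and $\mk u/\mk w$ is a nontrivial irreducible $\mk h$-module.
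\end{prop}

\begin{proof}
Let $\mk f$ be minimal among the subalgebras of $\mk h+\mk u$ that properly contain $\mk h$. It is transitive by Lemma \ref{lem:sat}. Put $\mk u'=\mk f\cap\mk u$, so that $\mk f=\mk h+\mk u'$.

The subalgebra $\mk h+[\mk u',\mk u']$ equals $\mk h$ or $\mk f$. In the second case $\mk u'=\mk w+[\mk u',\mk u']$, and since $\mk u'$ is nilpotent this gives $\mk u'=\mk w$, which is false. Therefore $[\mk u',\mk u']\subseteq\mk w$, and $\mk w$ is an ideal of $\mk f$. The $\mk h$-module $V=\mk u'/\mk w$ is irreducible by the minimality of $\mk f$. It is nontrivial, since otherwise $\mk u'$ would normalize $\mk h$.

It remains to prove that $\mk u'=\mk u$. Take $Z\in\mk u$. By Proposition \ref{prop:inv}, $Z$ normalizes both $\mk f$ and $\mk w$. So $[\mk h,Z]\subseteq\mk f\cap\mk u=\mk u'$, and $X\mapsto[X,Z]$ induces a $1$-cocycle $\mk h/\mk w\to V$. By \eqref{eq:white}, there is $Z'\in\mk u'$ with $[\mk h,Z-Z']\subseteq\mk w$. Then $Z-Z'$ normalizes $\mk h$, so it lies in $\mk h\cap\mk u=\mk w$. Hence $Z\in\mk u'$.
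\end{proof}

\begin{proof}[Proof of the Main theorem]
One direction is Proposition \ref{prop:suff}. For the other, let $H$ be saturated and put $\widehat{\mk h}=N_{\mk g}(\mk h)$. After a conjugation, some $\mk q_\Phi$ is minimal among the parabolic subalgebras containing $\widehat{\mk h}$. We apply Lemma \ref{lem:minpar} to $\widehat{\mk h}$.

Suppose first that $\mk h_\Phi=p(\widehat{\mk h})$ has a proper totally geodesic orbit in $B_\Phi$. The closure of its group in $I^0(B_\Phi)$ preserves that orbit. So the preimage of this closure in $Q_\Phi$ is not transitive on $M$, and by Lemma \ref{lem:sat} its Lie algebra is $\mk h$. It follows that $\mk h=p^{-1}(\mk h_\Phi)$ and that $\mk h_\Phi$ generates a closed subgroup. The equivariant submersion $M\to B_\Phi$ does not increase the codimension of orbits, so this subgroup acts with cohomogeneity one. By Proposition \ref{prop:suff}, $H$ is of type (a).

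From now on we have $\widehat{\mk h}+\mk u_\Phi\supseteq\mk g'_\Phi$, and the image of $\widehat{\mk h}$ in $\mk q_\Phi/\mk u_\Phi$ is reductive. There are three cases.

\textsc{Case 1:} $\widehat{\mk h}\ne\mk h$. By Lemma \ref{lem:sat}, $\widehat{\mk h}$ is transitive and $H$ is the kernel of a homomorphism $N_G^0(H)\to\R$. Proposition \ref{prop:inv}, with $\mk f=\widehat{\mk h}$ and $E=\mk h$, shows that $\mk u_\Phi\subseteq\widehat{\mk h}$. So $H$ is of type (c), with $G'=N_G^0(H)$.

\textsc{Case 2:} $\widehat{\mk h}=\mk h\supseteq\mk u_\Phi$. The radical of $\mk q_\Phi$ is central modulo $\mk u_\Phi$, so it normalizes $\mk h$ and thus lies in $\mk h$. Hence $\mk h/\mk u_\Phi=\mk g'_\Phi\oplus\mk c\oplus\mk z_\Phi$. The subalgebra $\mk c$ is its own normalizer in $\mk c_\Phi$, so it generates a closed subgroup. By Proposition \ref{prop:suff}, $H$ is of type (b).

\textsc{Case 3:} $\widehat{\mk h}=\mk h\not\supseteq\mk u_\Phi$. Proposition \ref{prop:key} applies. So the normalizer $\mk g'$ of $\mk w=\mk h\cap\mk u_\Phi$ in $\mk q_\Phi$ contains $\mk h+\mk u_\Phi$, which is transitive and contains $\mk g'_\Phi$. Thus $\mk w$ is admissible. Let $\mk h'$ be a complement given by Proposition \ref{prop:affine} for $\mk g'$. Then $\mk h'\cap(\mk h+\mk u_\Phi)$ and $\mk h$ are both complements for $\mk h+\mk u_\Phi$. They are conjugate under $\exp\mk u_\Phi$, so we may assume $\mk h\subseteq\mk h'$. As $\mk h'$ is not transitive, $\mk h=\mk h'$. By Proposition \ref{prop:affine}(c), $\mk w$ is protohomogeneous, and $H$ is of type (d).

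The last assertion of the Main theorem follows from Theorem \ref{thm:linear}, applied to the image of $G'$ in $\mathrm{GL}(V)$.
\end{proof}

\begin{rem}\label{rem:cover}
Let $M'=\Delta\backslash M$ be any connected Riemannian homogeneous space, with universal cover $M$. The group $I^0(M')$ lifts to the identity component $G$ of the centralizer of $\Delta$, which is closed and transitive. The C1-actions on $M'$ therefore come from those groups in the Main theorem, for this $G$, whose orbits have closed images in $M'$.
\end{rem}

\section{Triangular solvmanifolds}\label{sec:solv}

In this section and the next, $M=S$ is a triangular solvmanifold, $o$ is its identity element, and $G=I^0(M)$. The group $\Gamma$ consists of the isometries that fix $o$ and normalize $S$.

\subsection{The position of the solvable group}

The following is essentially due to Alekseevskii \cite{Al71} and to Gordon and Wilson \cite{GW}. We prove it in the form we need.

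\begin{prop}\label{prop:struct}
The Iwasawa decomposition of $\bg$ can be chosen so that $\mk s\subseteq\mk b:=\mk q_\varnothing$. Then the following hold.
\begin{enumerate}[\normalfont(a)]
\item $\mk s$ is the set of elements of $\rad\mk b$ with only real eigenvalues on $\mk b$. It is an ideal of $\mk b$ and contains every $\mk u_\Phi$.
\item $\mk s=\mk a\oplus\mk n\oplus(\mk s\cap\mk r)$. Its elements have only real eigenvalues on $\mk g$, and $\mk g_o$ projects onto $\bg_y$.
\item The isometries normalizing $\mk b$ form the group $S\Gamma$, and $\Gamma$ has Lie algebra $\mk b\cap\mk g_o$.
\end{enumerate}
\end{prop}

\begin{proof}
As $\mk s$ is transitive and solvable, Lemma \ref{lem:minpar} shows that it lies in a minimal parabolic subalgebra, which we take as $\mk b$. Put $\mk u=\mk u_\varnothing$. We will use twice that an element of $\mk g_o$ commuting with $\mk s$ is zero: its Killing field is $S$-invariant and vanishes at $o$.

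(a) We first show that $\mk u\subseteq\mk s$. Write the solvable algebra $\mk s+\mk u$ as $\mk s\oplus\mk t$ with $\mk t\subseteq\mk g_o$. By Proposition \ref{prop:inv}, $\mk s$ is an ideal of it. So the complex weights of its adjoint representation are real on $\mk s$. They vanish on $\mk u$, and hence they are real everywhere. But $\mk t$ acts semisimply with imaginary eigenvalues. Therefore $\mk t$ commutes with $\mk s$, and $\mk t=0$.

Next we show that $\mk s\subseteq\rad\mk b$. Let $\mk c$ be a Levi subalgebra of $\mk b$, which is compact, and let $Z$ be the $\mk c$-component of some $X\in\mk s$. On each composition factor of the $\mk b$-module $\mk u\otimes\C$, the radical acts by scalars, while $Z$ has imaginary eigenvalues with sum zero. Since $X$ has real eigenvalues there, those of $Z$ are all equal, hence zero. Also, $Z$ acts trivially on $\rad\mk b/\mk u$. So $Z$ lies in the centralizer of $\rad\mk b$ in $\mk c$. This centralizer generates a compact normal subgroup of $Q_\varnothing$. As $M$ is contractible, $(Q_\varnothing)_o$ is a maximal compact subgroup and contains it. Being normal, it acts trivially on $M$. Hence $Z=0$.

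Now $\mk u\subseteq\mk s\subseteq\rad\mk b$, so $\mk s$ is an ideal of $\mk b$ and has real eigenvalues on $\mk b$. We have $\rad\mk b=\mk s\oplus(\rad\mk b\cap\mk g_o)$. If an element $X+Z$ of this sum has real eigenvalues, then all weights of $\rad\mk b$ vanish on $Z$. So $Z$ commutes with $\mk s$ and is zero. Finally, $\mk u_\Phi$ lies in $\rad\mk b$ and acts nilpotently.

(b) Let $\mk z$ be the center of the centralizer of $\mk a$ in $\bg_y$. Then $\rad\mk b=\mk z\oplus\mk a\oplus\mk n\oplus\mk r$. By (a), $\mk s$ contains $\mk a\oplus\mk n$. Since $\mk z$ acts faithfully on $\mk n$ with imaginary eigenvalues, elements of $\mk s$ have no $\mk z$-component. This gives the decomposition of $\mk s$, and shows that its eigenvalues on $\mk g/\mk b$ are real. The last claim follows from $\mk g=\mk s\oplus\mk g_o$.

(c) By (a), an isometry normalizing $\mk b$ normalizes $\mk s$. The converse holds by (b), because $\mk b$ is the preimage of the normalizer of $\mk a\oplus\mk n$ in $\bg$. The last claim follows since $\mk b$ is its own normalizer.
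\end{proof}

By part (b), $y$ is the only fixed point of $G_o$ in $Y$. So $\pi$ is equivariant under the full isometry group of $M$. Its fibres are the orbits of $\mk s\cap\mk r$.

Put $\mk s_\Phi=\mk s\cap\rad\mk q_\Phi$. It contains $\mk u_\Phi$, so it is an ideal of $\mk q_\Phi$. The algebra $\mk s$ is the sum of $\mk s_\Phi$ and the Iwasawa subalgebra $\mk g'_\Phi\cap(\mk a\oplus\mk n)$. In particular, $\mk p_\Phi=\mk g'_\Phi\ltimes\mk s_\Phi$ is a subalgebra with radical $\mk s_\Phi$. Proposition \ref{prop:inv} applies to $\mk t=\mk s_\Phi$ and settles the admissibility condition.

\begin{cor}\label{cor:adm}
If a subspace of $\mk g$ is invariant under a transitive subalgebra of $\mk q_\Phi$ containing $\mk g'_\Phi$, then it is invariant under $\mk p_\Phi$. \qed
\end{cor}

\subsection{The three families}

\begin{proof}[Proof of Theorem {\normalfont\ref{thm:A}}]
We first check that the listed actions have cohomogeneity one. In (a), the orbit through $o$ is $S_{\mk v}$, with normal space $\mk v$. Either it is a hypersurface, or the slice representation is transitive on the unit sphere. In (c), the condition in part (a) of the Main theorem holds by Proposition \ref{prop:struct}(b).

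In (b), the module $V$ is irreducible. So the nilpotent ideal $[\mk p_\Phi,\mk s_\Phi]$ acts trivially on it, and Proposition \ref{prop:affine} applies. The elements of $\mk s_\Phi$ act on $V$ with real eigenvalues and commute with $\mk g'_\Phi$ there, so they act by scalars. Since $\mk p_\Phi=\mk s\oplus(\mk p_\Phi\cap\mk g_o)$, the image of $\mk p_\Phi\cap\mk g_o$ in $\mk{gl}(V)$ is a maximal compact subalgebra of $\mk g'_\Phi$. It is therefore transitive on rays. So $H$ has closed orbits, and its closure acts with cohomogeneity one.

Conversely, take a saturated $H$ and go through the types that arise in the proof of the Main theorem. The reductive type gives family (c). The compact type does not occur, since there $\mk h\supseteq\mk g'_\Phi+\rad\mk q_\Phi\supseteq\mk s$.

In the character type, Corollary \ref{cor:adm} applied to $\mk h$ shows that $S\subseteq G'=N_G^0(H)$. The homomorphism $G'\to\R$ is nontrivial on $S$, since $S$ is transitive. Its kernel in $S$ has the same orbits as $H$, and it equals $S_{\mk v}$ for a line $\mk v$ in $\mk s^0=\mk s\ominus[\mk s,\mk s]$.

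In the affine type, Corollary \ref{cor:adm} applied to $\mk w$ gives $\mk s\subseteq\mk g'$. We use the affine action of $G'$ on $V$, with the origin fixed by $G'_o$. Since $\mk u_\Phi\subseteq\mk s$, the image of $\mk s$ contains all translations. There are two cases.

\textsc{Case 1:} $\mk g'_\Phi$ acts nontrivially. Then it acts through one simple ideal $\mk g'_\Psi$, where $\Psi\subseteq\Phi$, and $(\mk g'_\Psi,V)$ appears in \eqref{eq:list}. As above, $\mk s_\Psi$ acts linearly by scalars. So the image of $\mk p_\Psi$ is $\mk g'_\Psi\ltimes V$, possibly extended by the homotheties. It follows that $[\mk p_\Psi,\mk s_\Psi]$ maps onto the translations. Its kernel is an ideal as in family (b), and the corresponding complement is $\mk h\cap\mk p_\Psi$. This subalgebra of $\mk h$ already acts with cohomogeneity one, so it has the same orbits as $H$.

\textsc{Case 2:} $\mk g'_\Phi$ acts trivially. Then $\mk s$ acts linearly through $\mk s_\Phi$, which is central in $\mk g'/\mk u_\Phi$ and has real eigenvalues. By irreducibility, it acts by a character $\chi$. So the affine action has the form $X\cdot v=\chi(X)v+f(X)$, where $f\colon\mk s\to V$ is onto and
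\[
f([X,Z])=\chi(X)f(Z)-\chi(Z)f(X).
\]
We have $\mk s\cap\mk h=\ker f$. The elements of $\mk v=\mk s\ominus\ker f$ satisfy the identity defining $\mk s^\chi$, so it remains to arrange $\mk v\perp H_\chi$ and to study $\Gamma_{\mk v}$.

If $\dim V=1$, then $G'_o$ fixes every point of $V$. Moving the origin conjugates $H$ and adds an arbitrary multiple of $\chi$ to $f$. So we may assume $\mk v\perp H_\chi$. Then $S_{\mk v}$ has the same orbits as $H$.

If $\dim V\ge2$, put $\mk k'=\mk g'\cap\mk b\cap\mk g_o$. Since $\mk q_\Phi=\mk g'_\Phi+\mk b$, we have $\mk g'=\mk g'_\Phi+\mk s+\mk k'$. So the linear image of $\mk g'$ is spanned by that of $\mk k'$ and scalars. As $\mk g'_o$ acts by skew-symmetric operators, it has the same image as $\mk k'$. Hence the group of $\mk k'$ is transitive on the spheres of $V\cong\mk v$. This group lies in $\Gamma^0_{\mk v}$ by Proposition \ref{prop:struct}(c). It fixes $H_\chi$, so $\mk v\perp H_\chi$. The groups $H$ and $\Gamma^0_{\mk v}\ltimes S_{\mk v}$ have the same singular orbit $S_{\mk v}$. Their other orbits are the level sets of the distance to it, so they coincide as well.
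\end{proof}

\section{The problem of congruence}\label{sec:congruence}

We give $Y$ the metric defined by the Killing form. A pair $(\Phi,\F)$ is \emph{basic} if $\Phi=\varnothing$ and $\F$ is a foliation of $A_\varnothing$ by parallel hyperplanes, or if $\F$ is the product of $A_\Phi$ with the orbit foliation of one of the following actions on $B_\Phi$:
\begin{enumerate}[(i)]
\item $B_\Phi$ has rank one, and the action has a singular orbit or is of solvable type (so that one orbit contains a complete geodesic);
\item $B_\Phi$ is irreducible, and the action has a totally geodesic singular orbit;
\item $B_\Phi$ is a product of two homothetic spaces of rank one, and the action is diagonal;
\item $\mk g'_\Phi$ is the split or the complex Lie algebra of type $\mathrm G_2$, graded as $\bigoplus_{j=-3}^3\mk g^j$ by the short simple root, and the action is orbit-equivalent to that of $\mk g^0\oplus\mk g^2\oplus\mk g^3$.
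\end{enumerate}
The main theorem of \cite{SS} says that every C1-action on $Y$ is orbit-equivalent to the pull-back of a basic pair. The class of basic pairs is stable under the isometries of $Y$ that fix $y$ and normalize $\mk a\oplus\mk n$. So the equivalence can be realized in $I^0(Y)$, and it lifts to $M$.

Let $\bar{\mk h}$ be the saturated Lie algebra of a C1-action on $Y$. A \emph{core} of the action is a parabolic subalgebra of $\bg$ that is minimal among those whose nilradical lies in $\bar{\mk h}$. By Lemma \ref{lem:unip}, any two cores are conjugate under $\bar H$.

\begin{lem}\label{lem:core}
The parabolic subalgebra of $\bg$ determined by $\Phi$ is a core of the action given by a basic pair $(\Phi,\F)$.
\end{lem}

\begin{proof}
The group $N_\Phi$ preserves every orbit, so only minimality is in question, and we may assume $\Phi\ne\varnothing$. If minimality fails, the nilradical $\mk n'$ of a proper parabolic subalgebra of $\mk g'_\Phi$ is tangent to all orbits in $B_\Phi$. We rule this out in each case.

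In (i), the orbits of $\mk n'$ are horospheres. A singular orbit cannot contain a horosphere, and a horosphere cannot contain a complete geodesic.

In (ii) and (iii), the stabilizer of the totally geodesic singular orbit is stable under a Cartan involution $\theta$. It would contain the nonzero ideal generated by $\mk n'$ and $\theta\mk n'$. The singular orbit would then contain a de Rham factor of $B_\Phi$, which it does not.

In (iv), the spaces $\mk g^j$ with $j\ne0$ are irreducible and pairwise nonisomorphic $\mk g^0$-modules. We have $[\mk g^{-1},\mk g^2]=[\mk g^{-2},\mk g^3]=\mk g^1$ and $[\mk g^{-3},\mk g^2]=\mk g^{-1}$. So any subalgebra properly containing $\mk g^0\oplus\mk g^2\oplus\mk g^3$ contains $\mk g^1$ and is transitive. Thus the given algebra is saturated. Its maximal unipotent subalgebras have dimension $4$ over $\R$ or $\C$, respectively, while $\mk n'$ has dimension at least $5$.
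\end{proof}

\begin{proof}[Proof of Theorem {\normalfont\ref{thm:B}}]
Suppose that a saturated $H$ is not transitive on $Y$. By Lemma \ref{lem:sat}, $\mk h$ contains the kernel of $\mk g\to\bg$, which is transitive on the fibres of $\pi$. So the action is pulled back from $Y$. In (a) and (b), the conditions are clearly sufficient, except that in (a) we must recover an action from its normal space. We do this first.

(a) Let $\mk v$ be the normal space at $o$ for an action in family (a) or (b) of Theorem \ref{thm:A}. In both families, $\mk h$ is the sum of $\mk h\cap\mk s$ and a subalgebra of $\mk g_o$. So the orbit through $o$ is the subgroup $S_{\mk v}$ with Lie algebra $\mk h\cap\mk s=\mk s\ominus\mk v$. The other orbits are the components of the level sets of the distance to $S_{\mk v}$. Thus $\mk v$ determines the action.

Now let an isometry $\varphi$ be an orbit equivalence between two such actions, with normal spaces $\mk v_1,\mk v_2$ and saturated groups $H_1,H_2$. Then $\varphi H_1\varphi^{-1}=H_2$, and $\mk h_i\cap\mk s=\mk s\ominus\mk v_i$ because $S$ acts freely. Each $S_{\mk v_i}$ is transitive on $Y$, so its Lie algebra projects onto $\mk a\oplus\mk n$. Hence the image of $\mk h_2$ in $\bg$ contains both $\mk n$ and $\varphi\mk n$. By Lemma \ref{lem:unip}, we can compose $\varphi$ with an element of $H_2$ so that it normalizes $\mk b$. By Proposition \ref{prop:struct}(c), $\varphi=s\gamma$ with $s\in S$ and $\gamma\in\Gamma$. It follows that $sS_{\gamma\mk v_1}s^{-1}=S_{\mk v_2}$.

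If there is a singular orbit, then $s=\varphi(o)$ lies in the singular orbit $S_{\mk v_2}$. So $\gamma\mk v_1=\mk v_2$.

Otherwise, $\gamma\mk v_1$ is spanned by a vector $\xi$ in some $\mk s^\chi$. Put $f=\langle\xi,\cdot\rangle$. The formula $X\cdot t=\chi(X)t+f(X)$ defines an affine action of $S$ on $\R$, in which the stabilizer of $t$ has Lie algebra $\ker(f+t\chi)$. Therefore $\mk v_2$ is spanned by $\xi+tH_\chi$ for some $t$. If $\chi=0$, we are done. If $\chi\ne0$, then $\chi\wedge f\ne0$, so $f+t\chi$ is not a character. It cannot satisfy the identity defining $\mk s^{\chi'}$ for any $\chi'\ne\chi$, since it would then be proportional to $\chi-\chi'$. So $\mk v_2\subseteq\mk s^\chi$, and orthogonality to $H_\chi$ forces $t=0$.

(b) The group $\Gamma$ acts on $Y$, fixes $y$, and normalizes $\mk a\oplus\mk n$. So it permutes the simple roots and the basic pairs. Let $\varphi$ be an orbit equivalence between the two actions. It maps cores to cores. By Lemma \ref{lem:core} and the conjugacy of cores, we can compose $\varphi$ with an element of $H_2$ so that it maps $\mk q_{\Phi_1}$ to $\mk q_{\Phi_2}$. The minimal parabolic subalgebras inside $\mk q_{\Phi_2}$ are conjugate under $G'_{\Phi_2}$. So Proposition \ref{prop:struct}(c) gives $\varphi=gs\gamma$ with $g\in G'_{\Phi_2}$, $s\in S$, and $\gamma\in\Gamma$. As $gs\in Q_{\Phi_2}$, we have $\gamma\Phi_1=\Phi_2$. Finally, $gs$ acts on $Y/N_{\Phi_2}$ as an element of $G'_{\Phi_2}A_{\Phi_2}$, and it carries $\gamma\F_1$ to $\F_2$.
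\end{proof}

We close with the nonsymmetric Damek--Ricci spaces. Here $\mk s=\R H_0\oplus E\oplus\mk z$, where $E$ is an orthogonal module over the Clifford algebra $\Cl(\mk z)$. The isometry group is $\Gamma\ltimes S$ \cite{Da}, so $Y$ is a point. The only nonzero spaces $\mk s^\chi$ are $\mk s^0=\R H_0$ and $E$. Theorems \ref{thm:A} and \ref{thm:B} give the following.

\begin{cor}
The orbit equivalence classes of C1-actions on a nonsymmetric Damek--Ricci space are the foliation by horospheres and one class for each $\Gamma$-orbit of nonzero subspaces $\mk v\subseteq E$ such that $\dim\mk v=1$ or $\Gamma_{\mk v}$ is transitive on the unit sphere of $\mk v$.
\end{cor}

In particular, apart from horospheres, every homogeneous hypersurface of such a space belongs to one of the isoparametric families constructed in \cite{DD}.

\end{document}
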